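\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}

\title[Bounded factorization into integrable flows]
{Bounded factorization of volume-preserving diffeomorphisms\\ into integrable flows in dimension $n\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Volume-preserving diffeomorphism, autonomous norm, entropy norm, fragmentation, quasimorphism}
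\subjclass[2020]{Primary: 57S05; Secondary: 58D05, 37C10, 37B40}

\begin{document}

\begin{abstract}
We prove that, on a connected manifold of dimension $n\ge3$, every compactly supported volume-preserving diffeomorphism isotopic to the identity is a product of at most $N$ time-one maps of steady divergence-free flows, where $N$ depends only on $n$. The flows can be chosen integrable: each of them rotates finitely many disjoint solid tori along their circles. Hence the autonomous norm and the entropy norm, which are unbounded for compact surfaces, are bounded in all higher dimensions, whatever the fundamental group. The result follows from a normal form: up to a bounded number of factors supported in balls, every such diffeomorphism is generated by a single flow of this kind.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the factorization problem
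\begin{equation}\label{eq:problem}
f=\exp(X_1)\circ\dots\circ\exp(X_N),\qquad \operatorname{div}X_j=0,
\end{equation}
on a connected $n$-manifold $M$ with a volume form $\Omega$. The datum $f$ belongs to $G(M)$, the identity component of the group of compactly supported volume-preserving $C^\infty$ diffeomorphisms. Thus $f$ is generated by a time-dependent divergence-free vector field, whereas the unknown compactly supported fields $X_j$ must not depend on time.

By a theorem of Thurston, \eqref{eq:problem} can always be solved for some $N$, see \cite{Ban} and \cite[Section 7]{KKK}. The least such $N$ is the \emph{autonomous norm} of $f$. If $M$ is compact and we allow as factors all elements of $G(M)$ of zero topological entropy, we obtain the \emph{entropy norm} of Brandenbursky and Marcinkowski \cite{BM}. The basic question about both norms is whether they are bounded.

For compact surfaces the answer is negative. The autonomous norm on the Hamiltonian group is unbounded for the sphere \cite{GG}, the disc \cite{BK1}, the torus \cite{BKS} and the surfaces of higher genus \cite{B1}. In \cite{BM} the entropy norm on $G(M)$ is shown to be unbounded for every compact oriented surface, by means of quasimorphisms dominated by the entropy; see \cite{B2} for recent developments.

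Upper bounds have been obtained when there is unlimited room to displace supports. This is so for the Hamiltonian group of $\R^{2n}$ \cite{BK2}, and for the groups of all diffeomorphisms isotopic to the identity studied by Burago, Ivanov and Polterovich \cite{BIP} and by Tsuboi \cite{Ts1,Ts2}. On the latter groups every conjugation-invariant norm is bounded. The situation is different for $G(M)$ with $M$ closed. An open set has room for only finitely many disjoint copies, and the group does carry unbounded norms in general. For instance, if $M$ is hyperbolic, the commutator length is unbounded because of quasimorphisms induced from $\pi_1(M)$ \cite{GG,Pol}; see also \cite{BK3} for the fragmentation norm. We know of no closed manifold of dimension $n\ge3$ for which the question is decided in the literature.

Here we decide it for all manifolds of dimension $n\ge3$. Our factors are \emph{twists}, that is, maps of the form
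\[
(\theta,y)\longmapsto(\theta+\rho(y),y)
\]
on finitely many disjoint solid tori $S^1\times(0,1)^{n-1}$, extended by the identity (Definition \ref{def:twist}). A twist is autonomous and has zero entropy. The results are these:
\begin{itemize}
\item in Theorem \ref{thm:normal} we show that every $f\in G(M)$ is the product of one twist, whose support has arbitrarily small volume, and of a bounded number of maps supported in balls;
\item in Theorem \ref{thm:main} we solve \eqref{eq:problem} with twists as factors and with $N$ depending only on $n$, so that the autonomous norm and the entropy norm are bounded independently of $M$;
\item in Corollary \ref{cor:final} we deduce that a homogeneous quasimorphism on $G(M)$ is determined by its values on twists, so that the quasimorphisms of \cite{BK1,BM} have no analogue for $n\ge3$, and that in finite volume the twists are coarsely dense for every bi-invariant metric.
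\end{itemize}

The main point is to shorten an arbitrarily long product of maps supported in balls. We concentrate almost all the volume at finitely many points, one for each itinerary through the balls. In dimension $n\ge3$ the loops described by these points can be made disjoint, so that the motions along them commute and form one twist. The remaining factors are of two kinds: a bounded number of twists and maps supported in balls, and a fixed number of maps of arbitrarily small volume, to which the displacement technique of \cite{BIP} applies.

Two preparations are needed. The first is a reduction to handlebodies of low index, along the lines of \cite{BIP,Ts1,Ts2}. In even dimensions we use for it the reordering of finger moves and Whitney moves known from four-dimensional topology \cite{Q}. The second is a bound for the commutator length in a ball, which bears on a question in \cite[Section 1.3.2]{BIP} and serves here as a tool. Its proof relies on approximation by permutations of cubes, an idea used by Shnirelman \cite{Sh} for the $L^2$-diameter.

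Section \ref{sec:prelim} collects standard material. The reduction to handlebodies is in Section \ref{sec:finger}, and the ball is treated in Section \ref{sec:ball}. Section \ref{sec:normal} contains the concentration argument and our first main theorem. The second one and its consequences are proved in Section \ref{sec:main}.

\section{Basic tools for volume-preserving diffeomorphisms}\label{sec:prelim}

We begin with notation and with the known results that will be used. Throughout, $n\ge3$, and $C$ denotes constants depending only on $n$. Manifolds have no boundary, except for the compact $n$-dimensional submanifolds that we introduce explicitly. We write $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Ball maps and twists}
For an open set $U$, let $\cD(U)$ be the group of end maps of compactly supported isotopies of $U$ starting at the identity. Let $G(U)=G(U,\Omega)$ be its subgroup preserving $\Omega$. By Moser's theorem \cite{Mo} with parameters, the isotopy to an element of $G(U)$ can be taken volume-preserving. Maps are extended by the identity outside $U$.

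\begin{definition}
A \emph{ball} is an open set diffeomorphic to $\R^n$. A \emph{disc} is a smoothly embedded closed $n$-disc, and a \emph{disc system} is a finite disjoint union of discs. A \emph{ball map} of $U$ is an element of $G(B)$ for some ball $B\subset U$; it is \emph{of volume} $<\varepsilon$ if one can take $\vol B<\varepsilon$. We denote by $\|f\|\le\infty$ the least number of ball maps with product $f$.
\end{definition}

In a connected manifold every disc system lies in a ball of slightly larger volume. So ball maps associated with disjoint balls multiply to one ball map.

\begin{definition}\label{def:twist}
A \emph{tube} is an open set with coordinates $(\theta,y)\in\R/\Z\times(0,1)^{n-1}$ in which $\Omega$ is a constant multiple of $d\theta\wedge dy$. A \emph{twist} is the time-one map of a vector field which is supported in finitely many disjoint tubes and has in each of them the form $\rho(y)\partial_\theta$, with a \emph{profile} $\rho\in C_c^\infty((0,1)^{n-1})$.
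\end{definition}

Twists, ball maps, and ball maps of volume $<\varepsilon$ form conjugation-invariant classes. We use this without comment to move factors of these types to either end of a product.

\begin{theorem}[Thurston; see {\cite[Chapter 5]{Ban}} and \cite{Mc}]\label{thm:thurston}
The group $G(B)$ is perfect for every ball $B$. If $U$ is connected and an isotopy in $G(U)$, generated by $X_t$, has zero flux $\int_0^1[\iota_{X_t}\Omega]\,dt\in H_c^{n-1}(U;\R)\cong H_1(U;\R)$, then its end map is a product of ball maps of $U$.
\end{theorem}

Every embedded circle is the core of a tube, and every class in $H_1(U;\R)$ is a real combination of disjoint circles. So twists realize every flux, and
\begin{equation}\label{eq:gen}
\text{each $f\in G(U)$ is the product of a twist and finitely many ball maps of $U$.}
\end{equation}

\subsection{Moser's theorem and extension of embeddings}

\begin{lemma}\label{lem:moser}
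Let $\Sigma_1,\dots,\Sigma_s$, $s\ge0$, be properly embedded submanifolds of $U$ of positive codimension, which near each point are coordinate subspaces in a common chart. Let $\Omega_0,\Omega_1$ be volume forms whose difference has compact support and zero integral on each component of $U\setminus\bigcup\Sigma_j$. Then $\Omega_0$ is carried to $\Omega_1$ by a compactly supported isotopy preserving every $\Sigma_j$.
\end{lemma}

\begin{proof}
By Moser's argument it is enough to write $\Omega_1-\Omega_0=d\iota_X\Omega_0$, with $X$ compactly supported and tangent to all $\Sigma_j$. A function $\psi$ supported in a coordinate cube can be written as
\[
\psi=\partial_1X_1+\sum_\pm\beta_\pm(x_1)\int_{\pm x_1>0}\psi\,dx_1,
\]
where $\beta_\pm$ are bumps of integral one in the two half-intervals, and $X_1$ is compactly supported and vanishes on $x_1=0$. Repeat this in the other variables and use a partition of unity. This solves the equation up to a form compactly supported in $U\setminus\bigcup\Sigma_j$. That form has zero integral on each component, so it has a compactly supported primitive there.
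\end{proof}

\begin{lemma}\label{lem:ext}
Let $U$ be connected.
\begin{enumerate}
\item[(i)] If $\varphi\in\cD(U)$ preserves $\Omega$ near a closed set $A$ with connected complement, then $\varphi\psi\in G(U)$ for some $\psi\in\cD(U\setminus A)$.
\item[(ii)] A volume-preserving embedding into $U$ of a neighbourhood of a disc system $D\subset U$ agrees near $D$ with an element of $G(U)$.
\item[(iii)] Let $A$ be a compact subset of any $n$-manifold with a volume form, with $\vol A<\vol U$. If $\varphi$ is an orientation-preserving embedding of a neighbourhood of $A$ into $U$, then $\psi\varphi$ preserves volume near $A$ for some $\psi\in\cD(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Lemma \ref{lem:moser} on $U\setminus A$, and (ii) follows from (i) and the disc theorem. For (iii), apply Lemma \ref{lem:moser} to $\Omega$ and to a volume form which equals $\varphi_*\Omega$ near $\varphi(A)$ and differs from $\Omega$ by a compactly supported form of integral zero.
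\end{proof}

Both lemmas hold in dimension two as well. The next one does not.

\begin{lemma}\label{lem:frames}
Let $g\in G(U)$ be the identity near a disc system $D$. Suppose that some isotopy from $\id$ to $g$ moves a frame at the centre of each disc along a null-homotopic loop in the frame bundle of $U$. Then $g\in G(U\setminus D)$.
\end{lemma}

\begin{proof}
Enlarge the discs slightly. Their space of embeddings is homotopy equivalent to a space of framed configurations. As $n\ge3$, its fundamental group is a product of fundamental groups of the frame bundle. So the loop of embeddings is contractible, and the isotopy extension fibration gives $g\in\cD(U\setminus D)$.
\end{proof}

If $U=B$ is a ball and $g$ has trivial germ at $x$, the class of the loop of frames at $x$ lies in $\pi_1(SO(n))=\Z/2$ and does not depend on the isotopy. We call it the \emph{sign} of $g$ at $x$. The sign on a disc is changed by a \emph{full rotation} about that disc, cut off radially in a slightly larger one. For $B$ of finite volume, let $|g|$ be the volume of the set where the germ or the sign of $g$ is non-trivial. By Vitali's covering theorem and Lemma \ref{lem:frames},
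\begin{equation}\label{eq:size}
|g|<\varepsilon\iff g\in G(B\setminus D)\ \text{for a disc system $D$ with }\vol(B\setminus D)<\varepsilon.
\end{equation}
The function $|\cdot|$ is subadditive and conjugation-invariant.

\subsection{Displacement and small isotopies}

\begin{lemma}[{\cite[Section 2]{BIP}}]\label{lem:tower}
Let $a\in G(M)$ and let $U,a(U),\dots,a^K(U)$ be pairwise disjoint, $K\ge1$. For $g_1,\dots,g_K\in G(U)$ we have
\[
g_1\cdots g_K=[h,a]\prod_{i=1}^Ka^ig_ia^{-i},\qquad h=\prod_{i=0}^{K-1}a^i(g_{i+1}\cdots g_K)a^{-i}.
\]
For $g,g'\in G(U)$, the commutator $[g,g']=[[g,a],g']$ is a product of four conjugates of $a^{\pm1}$.
\end{lemma}

A \emph{potential} of an isotopy generated by $X_t$ is a compactly supported $(n-2)$-form $\beta_t$, piecewise smooth in $t$, with $\iota_{X_t}\Omega=d\beta_t$. Let $\chi_1,\dots,\chi_s$ be a partition of unity, and let $\varphi^j_t$ be the isotopy with potential $(\chi_1+\dots+\chi_j)\beta_t$. The end map $g$ of the original isotopy satisfies
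\begin{equation}\label{eq:frag}
g=g_1\cdots g_s,\qquad g_j=(\varphi_1^{j-1})^{-1}\varphi_1^j\ \text{ has the potential }\ (\varphi_t^{j-1})^*(\chi_j\beta_t).
\end{equation}
If the $\chi_j$ are fixed and $\beta$ is $C^\infty$-small, then $g_j$ is $C^\infty$-close to $\id$, and its isotopy is supported close to $\supp\chi_j\cap\supp\beta$. A compact set is covered by $n+1$ families of disjoint balls. Hence $\|g\|\le n+1$ for all sufficiently small potentials supported in a given compact set.

\section{Commutation of finger moves and reduction to handlebodies of low index}\label{sec:finger}

In this section we split a diffeomorphism into two factors, each avoiding a given submanifold, and a few ball maps. Crossings of the two submanifolds cannot be excluded by general position, but they can be commuted until they take place in two simultaneous groups.

\begin{proposition}\label{prop:two}
Let $V$ be connected, and let $L,L'\subset V$ be disjoint submanifolds, each a finite disjoint union of properly embedded copies of $\R^d$, where $2d\le n$. Every $f\in G(V)$ is the product of an element of $G(V\setminus L)$, an element of $G(V\setminus L')$ and five ball maps of $V$.
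\end{proposition}

\begin{proof}
Note that $d\le n-2$ and that a tubular neighbourhood of $L$ is a disjoint union of balls. Call $\varphi\in\cD(V)$ \emph{regular} if $\varphi(L')$ is transverse to $L$. The identity is regular. After composing with a generic small ball map supported near $L$, we may assume that $f$ is regular too.

Let $P_L$ be the group of end maps of compactly supported isotopies preserving $L$, and define $P_{L'}$ likewise. By isotopy extension, the path component $[\varphi]$ of $\varphi$ in the set of regular maps is the double coset $P_L\varphi P_{L'}$.

\emph{Step 1: moves.} Put $e=2d+1-n\le1$. If $e<0$, a generic path consists of regular maps, so $[f]=[\id]$ and we may go to Step 3. Let $e\in\{0,1\}$. We use coordinates $(u,v,w,z)\in\R^e\times\R^{d-e}\times\R^{d-e}\times\R$. A ball is \emph{adapted} to $\varphi$ if it is the region between two graphs over a box in $(u,v,w)$, and if in it
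\[
L=\{v=0,\ z=0\},\qquad \varphi(L')=\{w=0,\ z=h(u,v)\}.
\]
Transversality means that $0$ is a regular value of $h(\cdot,0)$.

A \emph{move} replaces $\varphi$ by $b\varphi$, where $b$ is compactly supported in the ball and changes only $z$. It replaces $h$ by a function $h'$. It is a \emph{finger move} if $h(\cdot,0)>0$ and
\[
h'(0)<0\quad(e=0),\qquad h'(\cdot,0)\text{ has exactly two zeros, both simple}\quad(e=1).
\]
Its \emph{spine} is a vertical segment in $\{v=w=0\}$ from $L$ to the graph of $h$. If $e=0$, the inverse of a finger move is again a finger move, after reflecting $z$. If $e=1$, the inverse is called a \emph{Whitney move}, and its spine is the $2$-disc $\{v=w=0,\ h'(u,0)\le z\le0\}$.

In a given adapted ball the moves of one kind form a connected set: the admissible new graphs do, and the maps $b$ producing a given graph form a convex set. So, without changing the class of the result, any move can be replaced by one whose adapted ball lies in a prescribed neighbourhood of its spine.

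Write $[\varphi]\to[\varphi']$ if finitely many finger moves in disjoint adapted balls take $\varphi$ into $[\varphi']$. This does not depend on the representative $\varphi$, since moves can be conjugated by $P_L$.

For a generic path $\varphi_t$ from $\id$ to $f$, the set $\{(x,t)\in L'\times[0,1]:\varphi_t(x)\in L\}$ is a compact $e$-manifold on which $t$ is a Morse function with distinct critical values. Near a critical point $\varphi_t(L')$ is a graph over $(u,v)$, and its $w$-component is removed by a change of coordinates preserving $L$. Passing a critical value is therefore a finger move or the inverse of one. Thus $[\id]$ and $[f]$ are joined by a chain of arrows, pointing in either direction.

\emph{Step 2: commutation.} Consider two families of moves at the same $\varphi$, the first consisting of finger moves. The spines of the second family have dimension at most $e+1$, and they meet $L$ and $\varphi(L')$ in sets of dimension at most $e$. We have $e<d$ and $1+(e+1)<n$. Hence a small isotopy preserving both $L$ and $\varphi(L')$ moves first the ends and then the interiors of the spines of the first family off those of the second. Conjugation by this isotopy does not change the class of the result. After localizing near the spines, all adapted balls are disjoint and all the moves commute.

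Apply this at $\varphi_1$. If $[\varphi_0]\to[\varphi_1]\to[\varphi_2]$, we obtain $[\varphi_0]\to[\varphi_2]$. If $[\varphi_0]\leftarrow[\varphi_1]\to[\varphi_2]$, performing both families gives $\varphi$ with $[\varphi_0]\to[\varphi]\leftarrow[\varphi_2]$. By induction the chain reduces to $[\id]\to[\varphi]\leftarrow[f]$. So $b'f\in P_L\,b\,P_{L'}$, where $b$ and $b'$ are each supported, with their isotopies, in one ball.

\emph{Step 3: volume.} Conjugating $b$ to the right end, we have in all cases
\[
f=b_1\,p\,q\,b_2,\qquad p\in P_L,\quad q\in P_{L'},\quad b_i\in\cD(B_i),
\]
for some balls $B_i$. Neither $L$ nor $L'$ separates any connected open set. By Lemma \ref{lem:moser} there is $\psi\in\cD(B_1)\cap P_L$ such that $b_1\psi$ preserves volume. Replace $b_1,p$ by $b_1\psi,\psi^{-1}p$, and treat $q,b_2$ in the same way. Now $pq$ preserves volume. The same lemma gives $\chi\in P_L\cap P_{L'}$ such that $p\chi$, and hence $\chi^{-1}q$, preserves volume. So we may assume that all four factors do.

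Finally, cut off the isotopy of $p$ in a tubular neighbourhood $U$ of $L$. This gives $b\in\cD(U)$ with $b^{-1}p\in\cD(V\setminus L)$. By Lemma \ref{lem:ext}(i), applied in each component of $U$, we can take $b\in G(U)$. Then $p$ is a ball map times an element of $G(V\setminus L)$. The same holds for $q$ and $L'$. With the initial perturbation, we have used five ball maps.
\end{proof}

We call an open set $V\subset M$ \emph{thin} if it is the interior of a compact connected $n$-submanifold having a handle decomposition with all indices less than $n/2$.

\begin{corollary}\label{cor:two}
\begin{enumerate}
\item[(i)] If $D$ is a disc system in a ball $B$, every element of $G(B\setminus D)$ is a product of seven ball maps of $B\setminus D$. In particular, if $\vol B<\infty$ and $|g|<\varepsilon$, then $g$ is a product of seven ball maps of volume $<\varepsilon$.
\item[(ii)] If $M$ is connected, every $f\in G(M)$ is a product of at most $C$ ball maps and at most $C$ elements of groups $G(V)$ with $V$ thin.
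\end{enumerate}
\end{corollary}

\begin{proof}
(i) Identify $B$ with $\R^n$ so that the discs are round and centred on a horizontal line. Let $L$ and $L'$ consist of the vertical rays going up and down from the discs. Their complements in $B\setminus D$ are balls, and Proposition \ref{prop:two} applies. The second assertion follows from \eqref{eq:size}.

(ii) We have $f\in G(V)$, where $V$ is the interior of a compact connected $n$-submanifold. Take a handle decomposition, ordered by index, with highest index $k$. If $k\ge n/2$, let $L$ be the union of the open cocores of the $k$-handles, and let $L'$ be a parallel copy. Then $d=n-k\le n/2$. Both $V\setminus L$ and $V\setminus L'$ are exhausted by connected handlebodies with indices less than $k$. Apply Proposition \ref{prop:two} and repeat the argument for both factors. The process stops after at most $n$ rounds.
\end{proof}

\section{Products of commutators in a ball}\label{sec:ball}

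The purpose of this section is to express a ball map through boundedly many twists. We first bound its commutator length. Let $X=(0,1)^n$, with the standard volume.

\subsection{A central extension}
Call $g\in G(X)$ \emph{$(K,\varepsilon)$-small} if it is a product of $K$ commutators in $G(W)$, for an open set $W\subset X$ with $\vol W<\varepsilon$. This property is conjugation-invariant, and both parameters add under products.

\begin{lemma}\label{lem:small}
\begin{enumerate}
\item[(i)] If $|g|<\varepsilon$ and $t\in G(X)$, then $[g,t]$ is $(7,14\varepsilon)$-small.
\item[(ii)] If $g$ is $(K,\varepsilon)$-small and $(K+1)\varepsilon<1$, then $g$ is $(9,(K+15)\varepsilon)$-small.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) First let $g\in G(\Int D)$, where $D$ is a disc of volume $<\varepsilon$. Choose a connected open set $W\supset D\cup t(D)$ of volume $<2\varepsilon$, and $t'\in G(W)$ equal to $t$ near $D$. Then $[g,t]=[g,t']$ is $(1,2\varepsilon)$-small. The general case follows from Corollary \ref{cor:two}(i).

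(ii) By Vitali's theorem we may assume that $W$ is the complement of a disc system. Then $g=g_1\cdots g_7$, with $g_j\in G(\Int D_j)$ for discs $D_j\subset W$. Let $A\subset W$ be a compact set whose interior contains the $D_j$ and supports isotopies to the entries of the $K$ commutators.

By Lemma \ref{lem:ext} there are a ball $W'$ of volume $<(K+1)\varepsilon$, a ball $U\subset W'$ with $\vol U>\vol A$, and $a\in G(W')$ such that $U,\dots,a^K(U)$ are disjoint. There is also a volume-preserving embedding $\iota$ of a neighbourhood of $A$ into $U$. The copy $\iota g\iota^{-1}$ is a product of $K$ commutators in $G(U)$, hence of two commutators in $G(W')$, by Lemma \ref{lem:tower}. On the other hand, it equals $\prod t_jg_jt_j^{-1}$, where $t_j\in G(X)$ extends $\iota|_{D_j}$. So it differs from $g$ by seven $(1,2\varepsilon)$-small factors.
\end{proof}

Let $\mathbf G$ be the group of all sequences $(g_k)$ in $G(X)$. Let $\mathbf N$ consist of the sequences with $|g_k|\to0$. Let $\mathbf N_0\subset\mathbf N$ consist of those which, for every $\varepsilon>0$, are eventually $(9,\varepsilon)$-small. By Lemma \ref{lem:small}, $\mathbf N_0$ is a normal subgroup, and
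\[
Z=\mathbf N/\mathbf N_0\quad\text{is central in}\quad E=\mathbf G/\mathbf N_0.
\]
The group $G(X)$ maps to $E$ through constant sequences. An element of $E$ is called $(K,\varepsilon)$-small if it has a representative with $(K,\varepsilon)$-small terms. Every other representative is then eventually $(K+9,2\varepsilon)$-small. So Lemma \ref{lem:small}(ii) gives
\begin{equation}\label{eq:closed}
\text{if $x\in E$ is $(K,\varepsilon)$-small for a fixed $K$ and all $\varepsilon>0$, then $x=1$.}
\end{equation}

\subsection{Piecewise affine maps}
Let $\widetilde{SL}_n(\R)$ be the connected double cover of $SL_n(\R)$. For $g\in G(X)$, let $\widetilde Dg\colon X\to\widetilde{SL}_n(\R)$ be the lift of $Dg$ which equals $1$ near $\partial X$. It obeys the chain rule, and it equals the sign wherever the germ of $g$ is trivial.

Let $S\subset\widetilde{SL}_n(\R)$ be the preimage of $SL_n(\Q)$, a dense subgroup. We need two facts about it.
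\begin{itemize}
\item Each element of $S$ is a product of at most $C$ commutators. Indeed, Gaussian elimination uses boundedly many elementary matrices, each of which is a commutator. The non-trivial element over the identity is the commutator of lifts of $\operatorname{diag}(-1,-1,1,\dots)$ and $\operatorname{diag}(1,-1,-1,\dots)$.
\item The group $H_2(S;\Z)$ is a torsion group. Indeed, $H_2(SL_n(\Q);\Z)=K_2(\Q)$ for $n\ge3$ \cite{Ma,St}, the group $K_2(\Q)$ is torsion \cite[\S11]{Mi}, and a finite central extension does not change rational homology.
\end{itemize}

The group $\Gamma=\Q^n\rtimes S$ acts affinely on $\R^n$. Let $\Lambda$ be the group, under composition and modulo null sets, of Borel maps $\lambda\colon X\to\Gamma$ such that $x\mapsto\lambda(x)x$ is a bijection of $X$ and the linear part of $\lambda(x)$ takes finitely many values in $S$.

A sequence $(g_k)$ \emph{represents} $\lambda$ if, for $x$ in a set of measure tending to $1$, the germ of $g_k$ at $x$ is that of the affine map $\lambda(x)$, and $\widetilde Dg_k(x)$ is the linear part of $\lambda(x)$. Every $\lambda$ has a representative. To see this, fill most of $X$ with finitely many disjoint compact sets on which $\lambda$ is constant and whose images are disjoint. Cover most of them with small disjoint discs having disjoint affine images, apply Lemma \ref{lem:ext}(ii), and correct the signs by full rotations. Products represent products, and the representatives of $1$ form $\mathbf N$. We thus obtain a central extension
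\[
1\to Z\to\widetilde\Lambda\to\Lambda\to1,\qquad\widetilde\Lambda\subset E.
\]

\begin{proposition}\label{prop:affine}
Every product of commutators in $\widetilde\Lambda$ is a product of at most $C$ commutators in $\widetilde\Lambda$.
\end{proposition}

\begin{proof}
For $\lambda,\mu\in\Lambda$, let $\{\lambda,\mu\}\in\widetilde\Lambda$ be the commutator of any two lifts. For a perfect subgroup $H\subset\Lambda$, let $H^\sharp$ be generated by the $\{\lambda,\mu\}$ with $\lambda,\mu\in H$. It maps onto $H$, and we say that $H$ \emph{splits} if $H^\sharp\cap Z=1$. If two perfect subgroups commute, so do their preimages, because $\{\cdot,\cdot\}$ is then a bihomomorphism with values in $Z$.

Let $T\subset\Lambda$ be the subgroup with linear part $1$. It is the full group of the ergodic equivalence relation given by rational translations. In particular, sets of equal measure are equidecomposable by such translations. For $Y\subset X$ of positive measure, let $T_Y$ consist of the elements of $T$ which are trivial outside $Y$. Every element of $T_Y$ is a product of three involutions in $T_Y$ \cite{Ry}, \cite[\S382]{Fr}. An involution is a product of two conjugate involutions with disjoint supports, hence a commutator. So every element of $T_Y$ is a product of three commutators.

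\emph{Step 1: $T$ splits.} Let $\mathfrak A\subset T$ be the union over $k$ of the groups permuting the cubes of side $1/k!$. It is dense in $T$ for the metric $\vol\{t\ne t'\}$. It is also an increasing union of alternating groups, each embedded in a later one as the diagonal of an even number of copies. Such an embedding kills the Schur multiplier $\Z/2$. So $\mathfrak A$ is perfect and $H_2(\mathfrak A;\Z)=0$, and therefore $\mathfrak A$ splits.

Suppose that $\prod_{i=1}^m[t_i,t_i']=1$ in $T$, and put $z=\prod\{t_i,t_i'\}$. Choose $s_i,s_i'\in\mathfrak A$ at distance $<\varepsilon$ from $t_i,t_i'$. The even permutation $\prod[s_i,s_i']$ has support of measure $<4m\varepsilon$. By \cite{Ore}, it is a commutator $[u,v]$ of elements of $\mathfrak A$ supported in the same set. Since $\mathfrak A$ splits, $\prod\{s_i,s_i'\}=\{u,v\}$. By Lemma \ref{lem:small}(i), this element is $(7,56m\varepsilon)$-small, and it differs from $z$ by $2m$ factors which are $(7,14\varepsilon)$-small. Now \eqref{eq:closed} gives $z=1$.

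\emph{Step 2: constant linear part.} Let $\Lambda_Y$ consist of the elements which are trivial outside $Y$ and have constant linear part on $Y$. By equidecomposability, it is an extension of $S$ by $T_Y$, so it is perfect. By Step 1, the preimage of $T_Y$ is $T_Y^\sharp\times Z$. Hence the preimage of $\Lambda_Y$, divided by $T_Y^\sharp$, is a central extension of $S$ by $Z$. It is classified by a homomorphism $o_Y\colon H_2(S;\Z)\to Z$. On the class of a relation $\prod[A_i,B_i]=1$, the value of $o_Y$ is the $Z$-component of $\prod\{\alpha_i,\beta_i\}$, where $\alpha_i,\beta_i\in\Lambda_Y$ are any elements with linear parts $A_i,B_i$.

Choosing $\alpha_i,\beta_i$ to preserve both parts of a splitting of $Y$ shows that $o_{Y_1\sqcup Y_2}=o_{Y_1}o_{Y_2}$. Conjugation by $T$ shows that $o_Y$ depends only on $\vol Y$. So, for every $q$, the homomorphism $o_Y$ is the $q$-th power of another one. As $H_2(S;\Z)$ is torsion, $o_Y$ is trivial, and $\Lambda_Y$ splits.

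\emph{Step 3: $\Lambda$ splits.} For a finite partition $\cP$ of $X$, put $\Lambda_\cP=\prod_{Y\in\cP}\Lambda_Y$ and $T_\cP=\prod_{Y\in\cP}T_Y$. These groups split. If $\cP'$ refines $\cP$, then $R=\Lambda_\cP\cap\Lambda_{\cP'}$ is perfect, being an extension of $S^\cP$ by $T_{\cP'}$, and $\Lambda_\cP=T_\cP R=RT_\cP$. Hence $\Lambda_\cP^\sharp=T_\cP^\sharp R^\sharp=R^\sharp T_\cP^\sharp$, with $R^\sharp\subset\Lambda^\sharp_{\cP'}$. It follows that
\[
\Lambda_{\cP_1}^\sharp\Lambda_{\cP_2}^\sharp\subset T^\sharp\Lambda_{\cP_1\vee\cP_2}^\sharp T^\sharp.
\]
Conjugation by $T^\sharp$ permutes the groups $\Lambda_\cP^\sharp$. So $H=\bigcup_\cP T^\sharp\Lambda_\cP^\sharp$ is a subgroup.

It maps onto $\Lambda$, because $\lambda\in T\Lambda_\cP$ when $\cP$ is the partition by the linear part of $\lambda$. If $t\sigma\in Z$, with $t\in T^\sharp$ and $\sigma\in\Lambda_\cP^\sharp$, then $\sigma$ lies over $T_\cP$. So $\sigma\in T^\sharp$ and $t\sigma=1$. Thus $\widetilde\Lambda=H\times Z$ with $H\cong\Lambda$, and all commutators lie in $H$. Finally, every element of $T\Lambda_\cP$ is a product of at most $C$ commutators, since this holds in $T$ and in $S^\cP$.
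\end{proof}

\subsection{Linearization}
Let $r_j\to0$. We call a sequence $h_j\in G(X)$ \emph{negligible at scale $r_j$} if the $h_j$ have potentials, supported in a fixed compact subset of $X$, with the following property: after conjugation by the dilation $x\mapsto x/r_j$, the potentials tend to zero uniformly, together with each of their derivatives.

\begin{lemma}\label{lem:pettis}
If $h_j$ is negligible at scale $r_j$, then for large $j$ it is a product of $C$ commutators in $G(W_j)$, where $W_j$ is the $Cr_j$-neighbourhood of the support of its potential.
\end{lemma}

\begin{proof}
Put $G_2=G((-2,2)^n)$. The volume-preserving diffeomorphisms supported in $[-1,1]^n$ form a Polish group, and those lying in $G_2$ form an open subgroup $P$. Let $P_k\subset P$ be the set of products of $k$ commutators in $G_2$. It is analytic, since $G_2$ is a countable union of such Polish groups, and $P=\bigcup P_k$ by Theorem \ref{thm:thurston}. So some $P_k$ is non-meagre and has the Baire property. By Pettis' theorem \cite[Theorem 9.9]{Ke}, $P_{2k}$ contains a neighbourhood of $\id$.

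Now dilate by $1/r_j$. Take a $\Z^n$-periodic partition of unity by bumps supported in translates of $[-\frac34,\frac34]^n$, group the bumps into their $5^n$ classes modulo $5\Z^n$, and apply \eqref{eq:frag}. For large $j$, each factor is a product of translates of elements of $P_{2k}$, and the corresponding translates of $(-2,2)^n$ are disjoint. So each factor is a product of $2k$ commutators.
\end{proof}

\begin{proposition}\label{prop:ball}
For every ball $B$, each $f\in G(B)$ is a product of at most $C$ commutators in $G(B)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ext} and scaling, we may assume that $B=X$. Write
\[
f=w(g)=\prod_{i=1}^m[g_{2i-1},g_{2i}],\qquad g_i\in G(X).
\]
Fix $\eta>0$, to be chosen in terms of $m$ and $n$. For a large integer $j$, put $\delta=j^{-2}$ and $r=j^{-3}$, so that $\delta^2\ll r\ll\delta$. We use the grid cubes $R$ of side $\delta$ and $Q$ of side $r$. By $R^-$ and $Q^-$ we denote the concentric closed cubes shrunk by the factor $1-\eta$. Implied constants are independent of $j$.

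\emph{Affine and nonlinear parts.} Choose $A_{i,R}\in\Gamma$ whose value and linear part are within $\delta^2$ of $g_i$ and $\widetilde Dg_i$ at the centre of $R$. Near $\partial X$, where all $g_i$ are trivial, take $A_{i,R}=1$. Then $A_{i,R}-g_i=O(\delta^2)$ on $R$. So for large $j$ the sets $A_{i,R}(R^-)\subset g_i(\Int R)$ are disjoint. Completing by translations, we obtain $a_i\in\Lambda$ equal to $A_{i,R}$ on each $R^-$. Let $\tilde a_i\in\widetilde\Lambda$ be a lift.

For $Q\subset R^-$, consider $A_{i,R}^{-1}g_i$ on $Q$, rescaled to the unit cube centred at $0$. It is a volume-preserving embedding $e$, which tends to the identity in $C^\infty$ uniformly in $Q$, because $\delta^2/r\to0$. Join $e$ to its affine part by the path $e(0)+(e(sx)-e(0))/s$, and then to the identity by a short path of volume-preserving affine maps. The velocity fields are small and divergence-free, so by the Poincar\'e lemma they have small potentials on a slightly smaller cube. Cutting these off gives $h_{i,Q}\in G(\Int Q)$, equal to $A_{i,R}^{-1}g_i$ near $Q^-$, such that $h_i=\prod_Qh_{i,Q}$ is negligible at scale $r$.

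On $Q^-$ the lifted derivatives of $g_i$ and $A_{i,R}h_i$ agree, being nearby lifts of one matrix. The cubes $Q^-$ omit a set of measure $<3n\eta$ when $j$ is large. So in $E$ we have $g_i=\tilde a_ih_ie_i$, where $e_i$ has a representative whose terms satisfy $|\cdot|<3n\eta$. By Lemma \ref{lem:small}(i),
\begin{equation}\label{eq:expand}
f=x\cdot w(\tilde ah)=x\cdot\prod_{l=1}^{4m}v_lh_{i_l}^{\pm1}v_l^{-1}\cdot w(\tilde a)\qquad\text{in }E.
\end{equation}
Here $x$ is $(14m,84mn\eta)$-small, and each $v_l$ is a word of length at most $4m$ in the $\tilde a_i^{\pm1}$.

\emph{Good and bad cubes.} Apply the letters of $v_l$ to $Q$ one after another. Call $Q$ \emph{good} for $l$ if at each step its current image lies in a single $R^-$, for a letter $\tilde a_i$, or in a single $A_{i,R}(R^-)$, for a letter $\tilde a_i^{-1}$. At the first step where a bad cube fails, its image has diameter $O(r)$, so it lies in a set of measure $n\eta+O(r/\delta)$ independent of the cube. Hence, for large $j$, the cubes which are bad for $l$ have total volume $<5mn\eta$. By Lemma \ref{lem:pettis}, their contribution to the $l$-th factor of \eqref{eq:expand} is $(C,Cm\eta)$-small.

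On a good cube, $v_l$ is given by a single $A\in\Gamma$ whose linear part is bounded independently of $j$. The homomorphisms
\[
h\mapsto v_lhv_l^{-1}\qquad\text{and}\qquad h\mapsto AhA^{-1}
\]
from $G(\Int Q)$ to $E$ agree modulo $Z$, because germs and lifted derivatives agree on sets of measure tending to $1$. Since $Z$ is central and $G(\Int Q)$ is perfect, they are equal. For fixed $l$ the images $A(\Int Q)$ are disjoint. So the good cubes contribute to the $l$-th factor an actual diffeomorphism, which is negligible at scale $r$. The product $H$ of these $4m$ diffeomorphisms is negligible as well.

\emph{Conclusion.} We have obtained $f=x'Hw(\tilde a)$ in $E$, where $x'$ is $(K,K\eta)$-small for some $K=K(m,n)$. Choose $\eta$ with $(K+1)K\eta<1$, and then $j$ large. Then $x'$ is a product of nine commutators by Lemma \ref{lem:small}(ii). The elements $H$ and $w(\tilde a)$ are products of $C$ commutators, by Lemma \ref{lem:pettis} and Proposition \ref{prop:affine}. Pass to representatives and take a sufficiently late term. The error from $\mathbf N_0$ adds nine commutators.
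\end{proof}

\begin{corollary}\label{cor:ball}
Let $M$ be connected, of finite volume. There is a twist $a$ such that every ball map of $M$ is a product of at most $C$ conjugates of $a^{\pm1}$.
\end{corollary}

\begin{proof}
Let $f\in G(B)$. Choose a disc $D_1\subset B$, and a disc system $D_2\subset B$ disjoint from $D_1\cup f(D_1)$, both of volume $0.3\vol B$. By Lemma \ref{lem:ext}(ii), some $g\in G(B\setminus D_2)$ equals $f$ near $D_1$. After correcting its sign, $g^{-1}f\in G(B\setminus D_1)$. By Corollary \ref{cor:two}(i), $f$ is a product of $14$ ball maps in balls of volume at most $0.7\vol B$. Doing this twice gives $196$ ball maps in balls of volume at most $0.49\vol M$.

By Lemma \ref{lem:ext}(iii), $M$ contains a tube of almost full volume. A twist $a$ with profile $\frac12$ on most of this tube displaces a disc of volume $>0.49\vol M$. Each of the $196$ maps is conjugate to a ball map of the interior of that disc. Now apply Proposition \ref{prop:ball} and Lemma \ref{lem:tower}.
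\end{proof}

\section{A normal form on arbitrary manifolds}\label{sec:normal}

We turn to manifolds with arbitrary fundamental group, where $\|\cdot\|$ need not be bounded. We show that one twist accounts for this failure.

\subsection{Concentration of the volume at finitely many points}

\begin{proposition}\label{prop:atoms}
Let $V$ be the interior of a compact connected $n$-submanifold of $M$, and let $f\in G(V)$. There is $K$ such that, for every $\varepsilon>0$, the map $f$ is a product in $G(V)$ of three twists, one ball map and $K$ ball maps of volume $<\varepsilon$.
\end{proposition}

\begin{proof}
By \eqref{eq:gen}, at the cost of one twist we may assume that $f=f_m\cdots f_1$ with $f_i\in G(B_i)$. We take the $B_i$ to be interiors of discs in $V$ whose boundaries are in general position. Let $\Delta_\alpha$ be the finitely many components of $V\setminus\bigcup\partial B_i$, and put $F_i=f_i\cdots f_1$, $F_0=\id$. An \emph{itinerary} is a sequence $\omega=(\alpha_0,\dots,\alpha_m)$ such that
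\[
X_\omega=\bigcap_{i=0}^mF_i^{-1}(\Delta_{\alpha_i})\neq\emptyset.
\]
These open sets partition $V$ up to a null set. Put $\mu_\omega=\vol X_\omega$.

\emph{Step 1: a model independent of $\varepsilon$.} Let $U_\alpha$ be the interior of a disc in $\Delta_\alpha$. Put $U=\bigcup U_\alpha$, and let $B\subset V$ be a ball containing $U$. Choose distinct points $x_\omega\in U_{\alpha_0}$, one for each itinerary. Choose $P_i\in G(B_i)$ such that $\Phi_i=P_i\cdots P_1$ satisfies
\[
\Phi_i(x_\omega)\in U_{\alpha_i}\qquad\text{for all $\omega$ and $i$},
\]
where $\Phi_0=\id$. This is possible, since either $\alpha_{i-1}=\alpha_i$, or both $\Delta_{\alpha_{i-1}}$ and $\Delta_{\alpha_i}$ lie in $B_i$.

Let $b\in G(B)$ agree with $\Phi_m$ near all $x_\omega$. An isotopy from $\id$ to $b^{-1}\Phi_m$ moves each $x_\omega$ along a loop. As $n\ge3$, these based loops are homotopic to disjoint embedded circles. Let $c$ be a twist in tubes around these circles, with profile $1$ on smaller concentric tubes. After composing $b$ with full rotations where necessary, $c^{-1}b^{-1}\Phi_m$ moves frames at all $x_\omega$ along null-homotopic loops.

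Take a disc system $D=\bigcup D_\omega$ around the points $x_\omega$, so small that $D$ lies in the smaller tubes, $b=\Phi_m$ near $D$, and $\Phi_i(D_\omega)\subset U_{\alpha_i}$ for all $i$. By Lemma \ref{lem:frames} and \eqref{eq:gen},
\begin{equation}\label{eq:model}
\Phi_m=b\,c\,c'q,
\end{equation}
where $c'$ is a twist of $V\setminus D$ and $q$ is a product of some number $K_0$ of ball maps of $V\setminus D$.

\emph{Step 2: change of the volume form.} Let $\nu_\omega\ge0$ be an $n$-form supported in $\Int D_\omega$, with integral $\mu_\omega$. For small $\tau>0$ put
\[
\Omega_0=\tau\Omega+(1-\tau)\sum_\omega\nu_\omega,\qquad\Omega_i=(\Phi_i)_*\Omega_0.
\]
Each $\Omega_i$ equals $\tau\Omega$ outside a compact subset of $U$. Since $\sum_{\omega:\alpha_i=\alpha}\mu_\omega=\vol\Delta_\alpha$, we have $\Omega_i(\Delta_\alpha)=\vol\Delta_\alpha$. In particular, $\Omega_i(U_\alpha)$ does not depend on $i$.

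There is a diffeomorphism $\kappa$ of $V$ which preserves all $B_i$ and $\Delta_\alpha$ and satisfies $\kappa_*\Omega=\Omega_0$. To obtain it, extend $\Omega_0$ over an outer collar of each component of $\partial V$, so that it equals $\Omega$ at the far end and has the same integral there as $\Omega$. Then apply Lemma \ref{lem:moser} with the hypersurfaces $\partial B_i$ and $\partial V$.

The assertion to be proved is invariant under this identification. So from now on we replace $f_i$ by $\kappa f_i\kappa^{-1}\in G(B_i,\Omega_0)$, change $f$, $F_i$ and $X_\omega$ accordingly, and work in $G(V,\Omega_0)$. We have $\Omega_0(X_\omega)=\mu_\omega$. The model of Step 1 is left unchanged.

\emph{Step 3: comparison with the model.} Put $\varepsilon'=(m+3)\tau\vol V$. Since $\Omega_0(V\setminus U)<\tau\vol V$, there is a disc system $O=\bigcup O_\omega$, with $O_\omega\subset X_\omega$, such that
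\[
F_i(O)\subset U\ \text{ for all }i,\qquad\Omega_0(O_\omega)<(1-\tau)\mu_\omega,\qquad\Omega_0(V\setminus O)<\varepsilon'.
\]
By Lemma \ref{lem:ext}(iii) there is an $\Omega_0$-preserving embedding $\iota$ of a neighbourhood of $O$ with $\iota(O_\omega)\subset\Int D_\omega$.

The map $\Phi_i\iota F_i^{-1}$, defined near $F_i(O)$, sends points of $U_\alpha$ to $U_\alpha$ and carries $\Omega_0$ to $\Omega_i$. By Lemmas \ref{lem:moser} and \ref{lem:ext}(ii), it extends to $\psi_i\in\cD(U)$ with $(\psi_i)_*\Omega_0=\Omega_i$. On the sets $U_\alpha$ outside $B_i$ the data for $i$ and $i-1$ coincide, and there we take $\psi_i=\psi_{i-1}$. Then
\[
p_i=\psi_i^{-1}P_i\psi_{i-1}\in G(B_i,\Omega_0),\qquad p_i=f_i\ \text{ near }F_{i-1}(O).
\]
We choose the $\psi_i$ successively, composing $\psi_i$ with full rotations about discs of $F_i(O)\cap B_i$, so that $p_i^{-1}f_i$ has trivial sign on $F_{i-1}(O)\cap B_i$. Then $|p_i^{-1}f_i|<\varepsilon'$ in $B_i$. By Corollary \ref{cor:two}(i), up to $7m$ ball maps of volume $<\varepsilon'$, the map $f$ equals
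\[
p_m\cdots p_1=\psi_m^{-1}\Phi_m\psi_0=(\psi_m^{-1}b\,\psi_0)\cdot\psi_0^{-1}(c\,c'q)\psi_0,
\]
where we used \eqref{eq:model}.

The maps $\psi_0,c,c',q$ preserve $\Omega_0$. Hence so does $\psi_m^{-1}b\,\psi_0\in\cD(B)$, which is therefore a ball map. On $V\setminus D$ we have $\Omega_0=\tau\Omega$. So $c'$ is a twist for $\Omega_0$, and $q$ is a product of $K_0$ ball maps of $\Omega_0$-volume $<\varepsilon'$.

The map $c$ is also a twist for $\Omega_0$. Indeed, it is the identity on the smaller tubes, and these contain the supports of the $\nu_\omega$. A Moser isotopy inside them commutes with $c$ and makes $\Omega_0$ independent of $\theta$. A change of the coordinates $y$ then makes it constant.

We take $K=7m+K_0$ and choose $\tau$ so that $\varepsilon'\le\varepsilon$.
\end{proof}

\subsection{Products of ball maps of small volume}
The union of several balls of small volume may enclose regions of large volume, and then it cannot be displaced. The next proof removes this obstacle with a second use of Proposition \ref{prop:two}.

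\begin{proposition}\label{prop:compress}
Let $V$ be thin. For every $K$ there is $\varepsilon>0$ such that each product $g=g_1\cdots g_K$ of ball maps of $V$ of volume $<\varepsilon$ satisfies $\|g\|\le2n+15$.
\end{proposition}

\begin{proof}
\emph{Step 1: a displacing map.} Take a Morse function on $\overline V$ corresponding to the handle decomposition, and let $\Sigma$ be the union of its descending manifolds. This is a compact connected set and a finite union of submanifolds of dimension $<n/2$. Every compact subset of $V$ is moved by some element of $\cD(V)$ into any given neighbourhood of $\Sigma$.

The vector field of a generic time-independent potential has no zero on $\Sigma$. Let $a_0$ be its flow at a small positive time, so that $x,a_0x,\dots,a_0^Kx$ are distinct for all $x\in\Sigma$. By compactness there is a finite-dimensional space of potentials whose fields take arbitrary values at these points, for every $x\in\Sigma$. Compose $a_0$ with their time-one maps, obtaining a family $a_s$. For $x\in\Sigma$ and $1\le i\le K$, the map $s\mapsto a_s^i(x)$ is a submersion near $s=0$. By Sard's theorem, $a=a_s$ satisfies $a^i(\Sigma)\cap\Sigma=\emptyset$ for $1\le i\le K$ and almost every small $s$.

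By \eqref{eq:frag} we may assume that $\|a\|\le n+1$. Let $U$ be a connected neighbourhood of $\Sigma$ such that $U,\dots,a^K(U)$ are disjoint, and put $\varepsilon=\vol U/K$.

\emph{Step 2: emptying the enclosed regions.} Each $g_i$ is a ball map of the interior of a disc of volume $<\varepsilon$. So there is a disc system $D$, disjoint from these discs, such that $W=V\setminus D$ has volume $<\vol U$.

All disc systems with the same number of components are smoothly isotopic. Hence there is a boundary chart $\R^{n-1}\times[0,\infty)$ of $\overline V$ in which the discs of $D$ are round and have disjoint vertical projections. Its interior is a ball $B\subset V$. Let $L_1,L_2\subset W$ be two disjoint families of vertical segments, each joining every disc to $\partial V$. By Proposition \ref{prop:two}, applied in $W$,
\[
g=r_1r_2b_1\cdots b_5,\qquad r_j\in G(W\setminus L_j),
\]
where the $b_i$ are ball maps of $W$.

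Let $V_0\subset V$ be the compact complement of a collar of $\partial V$. Take the collar so narrow that $\Int V_0$ contains $D$, the supports of $r_1,r_2$, and discs in $W$ carrying the $g_i$ and the $b_i$. Choose a disc $D'\subset B\setminus V_0$ close to $\partial V$. Moving almost all the mass of $D$ to $D'$, we obtain a volume form $\Omega'$ such that $\Omega'-\Omega$ is supported in $\Int(D\cup D')$ and has integral zero, and $\Omega'(V_0)<\vol U$.

The set $D\cup D'$ lies in one component of $B\setminus\supp r_j$, being connected through $L_j$ and the collar. So Lemma \ref{lem:moser} gives $\psi_j\in\cD(B)$ which commutes with $r_j$ and carries $\Omega'$ to $\Omega$. Then $t=\psi_1\psi_2^{-1}$ is a ball map, and
\[
g':=\psi_1g\psi_1^{-1}=r_1\cdot tr_2t^{-1}\cdot\prod_{i=1}^5\psi_1b_i\psi_1^{-1}.
\]
The last five factors are ball maps, since $\Omega'=\Omega$ on $V_0\setminus D$. Therefore $\|g\|\le\|g'\|+12$.

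\emph{Step 3: displacement.} The map $g'$ is the product of the $K$ ball maps $\psi_1g_i\psi_1^{-1}$ of the interior of $A=\psi_1(V_0)$, and $\vol A<\vol U$. The boundary $\partial V$ is connected, because all handles have index at most $n-2$. So $V\setminus A$ is connected. Move $A$ into $U$ by an element of $\cD(V)$, and correct it to an element of $G(V)$ by parts (iii) and (i) of Lemma \ref{lem:ext}. After this conjugation, Lemma \ref{lem:tower} gives $\|g'\|\le2\|a\|+1\le2n+3$.
\end{proof}

\subsection{Products of twists and the normal form}

\begin{lemma}\label{lem:merge}
Let $M$ be connected and $\varepsilon>0$. A product of $J$ twists equals the product of $8J$ ball maps and one twist whose tubes have total volume $<\varepsilon$.
\end{lemma}

\begin{proof}
Consider one tube. Let $\varphi_s$ be a compactly supported volume-preserving isotopy of $(0,1)^{n-1}$ from $\id$ to $\varphi$. Let $\chi\colon\R/\Z\to[0,1]$ be $0$ near $0$ and $1$ near $\frac12$. Then $\id\times\varphi$ is the product of the two ball maps
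\[
(\theta,y)\mapsto(\theta,\varphi_{\chi(\theta)}(y)),\qquad(\theta,y)\mapsto(\theta,\varphi_{\chi(\theta)}^{-1}\varphi(y)).
\]
The twist with profile $u-u\circ\varphi$ is a commutator of a twist with $\id\times\varphi^{-1}$, hence a product of four ball maps.

Given a profile $\rho$, let $\varphi$ be the translation by a small $\sigma>0$ in $y_1$ on a closed cube containing $\supp\rho$ in its interior. Write $\rho=\sum_{k\ge0}\rho_k$, with the $\rho_k$ supported in consecutive overlapping slabs of width $2\sigma$. Then $\rho'=\sum\rho_k\circ\varphi^k$ is supported in one box of width $2\sigma$, and
\[
\rho-\rho'=u-u\circ\varphi,\qquad u=\sum_k\sum_{0\le j<k}\rho_k\circ\varphi^j.
\]
If $\sigma$ is small, Lemma \ref{lem:ext} in dimension $n-1$ gives $\varphi'$ such that $\rho'\circ\varphi'$ is supported in a prescribed small cube. These operations can be done simultaneously in all tubes of one twist. So, at the cost of eight ball maps, a twist can be replaced by one in arbitrarily narrow tubes around prescribed circles $\{y=y_0\}$.

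A curve projects to a null set in $(0,1)^{n-1}$. We can therefore choose the points $y_0$ successively so that the circles of all $J$ twists are pairwise disjoint. The new twists then have disjoint tubes, and their product is a twist.
\end{proof}

Our first main result is the following normal form.

\begin{theorem}\label{thm:normal}
For each $n\ge3$ there is $N_0(n)$ with the following property. Let $M$ be a connected $n$-manifold with a volume form, let $f\in G(M)$ and $\varepsilon>0$. Then
\[
f=c\,b_1\cdots b_{N_0(n)},
\]
where the $b_i$ are ball maps and $c$ is a twist whose tubes have total volume $<\varepsilon$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:two}(ii), $f$ is a product of at most $C$ ball maps and at most $C$ elements of groups $G(V)$ with $V$ thin. For each of the latter, take first $K$ from Proposition \ref{prop:atoms}, and then the volume threshold from Proposition \ref{prop:compress}. The two propositions express that element as a product of three twists and $2n+16$ ball maps. Collect all twists at one end and apply Lemma \ref{lem:merge}.
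\end{proof}

\section{Boundedness of the autonomous and entropy norms}\label{sec:main}

The normal form and the results on the ball give our second main result, which answers the question of Section \ref{sec:intro}.

\begin{theorem}\label{thm:main}
For each $n\ge3$ there is $N(n)$ such that, for every connected $n$-manifold $M$ with a volume form, every $f\in G(M)$ is a product of at most $N(n)$ twists. Hence the autonomous norm on $G(M)$ is at most $N(n)$. If $M$ is compact, so is the entropy norm.
\end{theorem}

\begin{proof}
Every $f$ lies in $G(V)$ for a connected open set $V$ of finite volume. Apply Theorem \ref{thm:normal} and Corollary \ref{cor:ball} in $V$. Twists are autonomous by definition. The derivatives of their iterates grow at most linearly, so their topological entropy is zero.
\end{proof}

Recall that a homogeneous quasimorphism is a function $\psi\colon G(M)\to\R$ such that $\psi(f^k)=k\psi(f)$ for $k\in\Z$, and the defect $D_\psi=\sup|\psi(fg)-\psi(f)-\psi(g)|$ is finite.

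\begin{corollary}\label{cor:final}
Let $M$ be a connected manifold of dimension $n\ge3$ with a volume form.
\begin{enumerate}
\item[(i)] A homogeneous quasimorphism on $G(M)$ which vanishes on all twists is zero. In particular, if $M$ is compact, no non-zero homogeneous quasimorphism is bounded in absolute value by a multiple of the topological entropy.
\item[(ii)] For every $p\ge1$, each element of $G(M)$ is a product of $N(n)$ $p$-th powers.
\item[(iii)] If $\vol M<\infty$, then for every bi-invariant metric on $G(M)$ the distance from the set of twists is bounded.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), Theorem \ref{thm:main} gives $|\psi|\le N(n)D_\psi$, and a bounded homogeneous quasimorphism is zero. Part (ii) holds because twists have roots of all orders. For (iii), Corollary \ref{cor:ball} shows that ball maps lie at a uniformly bounded distance from $\id$, and Theorem \ref{thm:normal} applies.
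\end{proof}

\begin{remark}
The hypothesis $n\ge3$ in Theorem \ref{thm:main} is necessary, by \cite{BM}. Our proof gives no explicit value of $N(n)$, because Lemma \ref{lem:pettis} rests on a category argument. We do not know the optimal value.
\end{remark}

\end{document}
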